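\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Ca}[Th]{Corollary}
\newtheorem{Problem}[Th]{Problem}

\title[Traces to arbitrary sets]{Traces of Besov, Lizorkin--Triebel and Sobolev spaces to arbitrary subsets of $\mathbb R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $s\in(0,1)$, $p\in[1,\infty)$, $q\in(0,\infty]$. We describe intrinsically the traces of $F^s_{p,q}(\R^n)$ and $B^s_{p,q}(\R^n)$ to an arbitrary closed set with an arbitrary locally finite measure $\fm\ll\mathcal H^d$, where $s>\frac{n-d}p$. No thickness is assumed. In the Lizorkin--Triebel case a bounded linear extension operator always exists. In the Besov case one exists for all sets if and only if $q=p$ or $s>\frac np$. We also obtain a description and a bounded linear extension operator for the quasi-everywhere traces of $W^1_p(\R^n)$, $1<p<\infty$, to any Borel set.
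\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
The trace problem for a function space on $\R^n$ has two sides. One has to recognize the restrictions of its elements to a set $E$ from data on $E$, and one has to extend these restrictions back, linearly if possible. For Besov and Lizorkin--Triebel spaces of smoothness $s\in(0,1)$, Chikalov \cite{Ch} recently treated the closed \emph{$d$-thick} sets, for which $\mathcal H^d_\infty(E\cap Q_r(x))\ge cr^d$ whenever $x\in E$ and $r\le1$. Here $Q_r(x)$ is a ball in the $\ell_\infty$-norm. In this paper we dispense with thickness.

We define $B^s_{p,q}(\R^n)$ and $F^s_{p,q}(\R^n)$ by fractional Haj\l asz gradients, as in \cite{Ch}. The symbol $A^s_{p,q}$ stands for either space, with $p<\infty$ if $A=F$. Let $\fm$ be a Borel measure. A real Borel function $\phi$, considered up to $\fm$-null sets, is the \emph{trace} $\Tr f$ of $f$ if
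\[
\lim_{r\to0}\fint_{Q_r(x)}|f(y)-\phi(x)|\,dy=0\qquad\text{for $\fm$-a.e. }x.
\]
The traces form the space $A^s_{p,q}|^{\fm}$, which carries the quotient quasi-norm. An \emph{extension operator} is a right inverse of $\Tr$. The following is \cite[Problem~1.1]{Ch}.

\begin{Problem}\label{prob}
Let $s\in(0,1)$, $p\in[1,\infty]$, $q\in(0,\infty]$, $d\in[0,n]$ and $s>\frac{n-d}p$. Let $\fm\ll\mathcal H^d$ be a locally finite measure on a closed set $E$. Characterize the elements of $A^s_{p,q}|^\fm$, express their quasi-norm intrinsically, and decide whether there is a bounded linear extension operator.
\end{Problem}

\textbf{Previously known results.}
For Ahlfors--David regular sets see \cite{JW,SS,Sh06}. Jonsson \cite{J94} described Besov traces to arbitrary closed sets when $s>\frac np$, and approached general closed sets through atomic decompositions in \cite{J09}. Rychkov \cite{Ry} built linear extension operators for $d$-thick open sets. Theorems~1.2 and~1.3 of \cite{Ch} describe the traces when $E$ is $d$-thick and $\fm$ is the first term of a strongly $d$-regular sequence of measures. They give linear operators in the Besov case, and in the Lizorkin--Triebel case for $p>1$, $q\ge1$. Linearity for $p=1$ or $q<1$ is left open there. Every nonempty set is $0$-thick, so \cite{Ch} covers all sets when $s>\frac np$, in particular when $p=\infty$. We therefore take $p<\infty$ below. In the limiting case $s=\frac{n-d}p$, $q=1$, which Problem~\ref{prob} excludes, linear extension can fail; see \cite{BG,Ch2}.

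The traces of $W^1_p$ are known for all closed sets if $p>n$ \cite{Sh09}, and for $d$-thick sets if $p>\max\{1,n-d\}$ \cite{TV}. For $1<p\le n$ and general compact sets, Tyulenev \cite{Ty} asked for a description and a bounded linear extension operator. He obtained almost sharp results, with operators taking values in $W^1_{p-\epsilon}$.

Our method is closest to work on trees. Fefferman and Klartag \cite{FK} constructed linear extension operators on radially symmetric trees from products like those in \eqref{pi} below. Yang, Yuan and Zhao \cite[Theorem~2.1]{YYZ} treated all finite weighted trees for $1<p<\infty$, and applied the result to $\dot W^{2,p}(\R^2)$. They use the equilibrium potential as a time variable, average with respect to the equilibrium measure, and apply Hardy's inequality. The same mechanism underlies Lemma~\ref{hardy}. We have in addition to handle the interaction of adjacent dyadic cubes, the index $q$, the endpoint $p=1$, and boundary values defined only $\fm$-a.e.

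\textbf{Main results.}
Let $\cD_k$, $k\ge0$, consist of the half-open dyadic cubes $Q$ of level $k(Q)=k$ and side $\ell(Q)=2^{-k}$, and let $\cD=\bigcup_k\cD_k$. By $D_k(x)$ we denote the cube of $\cD_k$ containing $x$, and by $cQ$ the open cube concentric with $Q$ of side $c\ell(Q)$. For $a=\{a_Q\}_{Q\in\cD}$ put $a_k(x)=|a_{D_k(x)}|$ and
\[
\|a\|_{f^s_{p,q}}=\|\{2^{ks}a_k\}\|_{L_p(\ell_q)},\qquad
\|a\|_{b^s_{p,q}}=\|\{2^{ks}a_k\}\|_{\ell_q(L_p)}.
\]
A \emph{scale} is a positive sequence $\rho$ with $2^{s_0}\le\rho_{k+1}/\rho_k\le2$, where $s_0\in(0,1]$. The \emph{standard scale} is $\rho_k=2^{ks}$, with $s_0=s$. Put $w_Q=\rho_{k(Q)}^p|Q|$ and $\|a\|_\rho=(\sum_Qw_Q|a_Q|^p)^{1/p}$. For a finite measure $\tau$ put
\[
\cI_Q(\tau)=\|\{\tau(R)w_R^{-1/p}\}_{R\subset Q}\|_{\ell_{p'}},\qquad
\cI_{\ge k}(\tau)=\|\{\tau(R)w_R^{-1/p}\}_{k(R)\ge k}\|_{\ell_{p'}}.
\]
We call $\fm$ \emph{diffuse} if every Borel set of positive measure carries a probability measure $\tau\ll\fm$ with $\cI_{\ge k}(\tau)\to0$. For the standard scale we say \emph{$(s,p)$-diffuse}. We do not require $\fm$ to be $\sigma$-finite. Every measure in Problem~\ref{prob} is $(s-\epsilon,p)$-diffuse for small $\epsilon\ge0$ (Lemma~\ref{examples}).

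The size of the set inside $Q$ is measured by the capacity
\[
c_Q=\sup\{\cI_Q(\tau)^{-p}:\ \tau\ll\fm\text{ is a probability measure on }Q\},\qquad\sup\emptyset=0.
\]
From these capacities we construct, in Sections~\ref{prelim} and~\ref{ext}, numbers $\theta_Q\in[0,1]$, Lipschitz functions $0\le\eta_Q\le\theta_Q\chi_{4Q}$ and, when $c_Q>0$, probability measures $\tau_Q\ll\fm$ on $Q$. They depend on $\fm$, $p$, $\rho$, but not on $q$. The sums $\Lambda_k=\sum_{Q\in\cD_k}\eta_Q$ do not exceed $1$. For $R\in\cD_j$, $j<k$, put
\begin{equation}\label{pi}
\pi_k(x,R)=\eta_R(x)\prod_{j<i<k}(1-\Lambda_i(x)),\qquad
\pi_k(x,\emptyset)=\prod_{i<k}(1-\Lambda_i(x)).
\end{equation}
For fixed $k$ and $x$ these weights add up to $1$. Given a Borel function $\phi$, let $\phi_Q$ be a median of $\phi$ with respect to $\tau_Q$, with $\phi_Q=0$ if $c_Q=0$, and let $\phi_\emptyset=0$. The \emph{oscillation} of $\phi$ at $P\in\cD_k$ is
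\begin{equation}\label{osc}
\cO_P=\cO_P(\phi)=\theta_P\sup_{x\in4P}\sum_R\pi_k(x,R)\,|\phi_P-\phi_R|.
\end{equation}
If $\theta=1$ at the parent of $P$, only nearby cubes of the preceding level enter, and $\cO_P$ is an ordinary local oscillation. Where the set is thin, $\phi_P$ is compared with the medians on many larger cubes. As in \cite{TV}, we also need a Lebesgue point condition:
\begin{equation}\label{L}
\lim_{k\to\infty}\phi_{D_k(x)}=\phi(x)\qquad\text{for $\fm$-a.e. }x.\tag{L}
\end{equation}

\begin{Th}\label{F}
Let $s\in(0,1)$, $p\in[1,\infty)$, $q\in(0,\infty]$, and let $\fm$ be $(s,p)$-diffuse. A Borel function $\phi$ belongs to $F^s_{p,q}|^\fm$ if and only if \eqref{L} holds and $\cO(\phi)\in f^s_{p,q}$. In that case
\[
\|\phi\|_{F^s_{p,q}|^\fm}\approx\|\cO(\phi)\|_{f^s_{p,q}}.
\]
There is a bounded linear extension operator $F^s_{p,q}|^\fm\to F^s_{p,q}(\R^n)$, given by the same formula for all $q$. Its norm and the equivalence constants depend only on $n,s,p,q$.

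For $s=1$ and $1<p<\infty$, the same holds with $W^1_p$ and $f^1_{p,\infty}$ in place of $F^s_{p,q}$ and $f^s_{p,q}$.
\end{Th}

We call the last case the \emph{Sobolev case}. Let $C_{s,p}$ denote the Bessel capacity.

\begin{Ca}\label{qe}
Let $1<p<\infty$ and let $E\subset\R^n$ be any Borel set. The $C_{1,p}$-quasi-everywhere traces of $W^1_p(\R^n)$ to $E$, and the $C_{s,p}$-quasi-everywhere traces of $F^s_{p,q}(\R^n)$ to $E$, are described by Theorem~\ref{F}. They admit linear extension operators whose norms are bounded independently of $E$.
\end{Ca}

Theorem~\ref{F} includes $B^s_{p,p}=F^s_{p,p}$. For the other Besov spaces we vary the scale. Write $\|\phi\|_{\mathfrak B_\rho}=\|\cO(\phi)\|_\rho$, with the oscillation built from $\rho$, if \eqref{L} holds for that scale. Otherwise put $\|\phi\|_{\mathfrak B_\rho}=\infty$.

\begin{Th}\label{B}
Let $s\in(0,1)$, $p\in[1,\infty)$, $q\in(0,\infty]$, $q\ne p$, and $0<\epsilon<\min\{s,1-s\}$. Let $\fm$ be $(s-\epsilon,p)$-diffuse, and put $\frac1r=|\frac1p-\frac1q|$. Let $\mathcal W$ consist of the scales $\rho_k=2^{ks}\omega_k$ such that $2^{-\epsilon}\le\omega_{k+1}/\omega_k\le2^\epsilon$, with $\|1/\omega\|_{\ell_r}\le1$ if $q<p$ and $\|\omega\|_{\ell_r}\le1$ if $q>p$. Then, for every Borel function $\phi$,
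\[
\|\phi\|_{B^s_{p,q}|^\fm}\approx\inf_{\rho\in\mathcal W}\|\phi\|_{\mathfrak B_\rho}\quad(q<p),\qquad
\|\phi\|_{B^s_{p,q}|^\fm}\approx\sup_{\rho\in\mathcal W}\|\phi\|_{\mathfrak B_\rho}\quad(q>p).
\]
In particular, $\phi$ is a trace if and only if the right-hand side is finite. The constants depend only on $n,s,p,q,\epsilon$.
\end{Th}

\begin{Th}\label{dich}
Let $s\in(0,1)$, $p\in[1,\infty]$, $q\in(0,\infty]$. The space $A^s_{p,q}|^\fm$ has a bounded linear extension operator for all $E$ and $\fm$ in Problem~\ref{prob} if and only if
\[
A=F,\qquad\text{or}\qquad q=p,\qquad\text{or}\qquad s>n/p.
\]
In all other cases there is no such operator for $\fm=\mathcal L^n\lfloor_E$, where $E$ is one fixed locally finite union of closed cubes.
\end{Th}

Together with the case $p=\infty$ from \cite{Ch}, these theorems solve Problem~\ref{prob}. We do not treat $p<1$, $s>1$, or the space $W^1_1$.

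\textbf{Organization of the paper.}
\begin{itemize}
\item Section~\ref{prelim} discretizes the spaces and constructs $\theta_Q$ and $\tau_Q$.
\item Sections~\ref{ext} and~\ref{leb} define the extension, estimate it and identify its trace.
\item Section~\ref{direct} bounds the oscillations of a trace.
\item Section~\ref{proofs} assembles the main results.
\item Section~\ref{exam} contains examples of diffuse measures and the counterexample.
\end{itemize}

\section{Preliminaries}\label{prelim}
Distances are taken in the $\ell_\infty$-norm. The parent of $Q$ is $\widehat Q$, and $Q'$ usually runs over its children. We write $Q\sim R$ if $k(Q)=k(R)$ and the closures meet. Products of sequences are taken termwise. Implicit constants never depend on $\fm$, and they depend on $\rho$ only through $s_0$.

\subsection{Sequence spaces}
Let $M$ be the Hardy--Littlewood maximal operator. The Fefferman--Stein inequality \cite{FS} says that $M$ is bounded on $L_p(\ell_q)$ for $1<p<\infty$, $1<q\le\infty$. Put
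\[
\cN(Q)=\{R\in\cD:|k(R)-k(Q)|\le1,\ \dist(R,Q)\le5\ell(Q)\},\qquad a^*_Q=\sum_{R\in\cN(Q)}|a_R|.
\]
For every $\sigma>0$ we have $a_k^*\lesssim\sum_{|j-k|\le1}(M[a_j^\sigma])^{1/\sigma}$. Hence $a\mapsto a^*$ is bounded in all our sequence quasi-norms.

A family $\cC\subset\cD$ is \emph{Carleson} if $\sum_{Q\in\cC,\,Q\subset P}|Q|\le C|P|$ for all $P\in\cD$. Such a family has pairwise disjoint subsets $G_Q\subset Q$ with $|G_Q|\gtrsim|Q|$ \cite[Section~6]{LN}. Since $\chi_Q\lesssim(M\chi_{G_Q})^{1/\sigma}$, the Fefferman--Stein inequality gives the known equivalence (cf.\ \cite{FJ})
\begin{equation}\label{sparse}
\|a\chi_\cC\|_{f^s_{p,q}}\approx\|a\chi_\cC\|_{f^s_{p,\infty}},\qquad0<q\le\infty.
\end{equation}
For $x\in Q$ write $\Sigma_Qa(x)=\sum_{k\ge k(Q)}a_k(x)$.

\begin{Lm}\label{major}
Let $a\in f^s_{p,\infty}$ and let $\cC$ be Carleson. There are a sequence $\bar a\ge|a|$ and a family $\mathcal P\supset\cC\cup\cD_0$ such that $a^\sharp=\bar a\chi_{\mathcal P}$ satisfies
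\[
\|\bar a\|_{f^s_{p,\infty}}+\|a^\sharp\|_{f^s_{p,p}}\lesssim\|a\|_{f^s_{p,\infty}},\qquad\Sigma_Qa\lesssim\bar a_Q+\Sigma_Qa^\sharp.
\]
Moreover, $\bar a_R\le2^{1-s(k(R)-k(S))}a^\sharp_S$ if $S$ is the smallest cube of $\mathcal P$ containing $R$.
\end{Lm}
\begin{proof}
Put $\bar a_Q=\max_{R\supset Q}2^{(k(R)-k(Q))s}|a_R|$. Then $2^{ks}\bar a_k$ increases to $G=\sup_k2^{ks}a_k$. Let $\mathcal P'$ consist of the cubes at which $\lfloor\log_2(2^{k(Q)s}\bar a_Q)\rfloor$ is larger than at the parent, and let $\mathcal P=\mathcal P'\cup\cC\cup\cD_0$. The last assertion is then clear. Summing geometric series gives the bound for $\Sigma_Qa$, and also $\sum_k(2^{ks}(\bar a\chi_{\mathcal P'})_k)^p\lesssim G^p$. On $\cC\cup\cD_0$ use \eqref{sparse}.
\end{proof}

\subsection{Function spaces}
A \emph{fractional $s$-gradient} of $f$ is a sequence $\{g_k\}_{k\in\mathbb Z}$ of nonnegative functions such that, outside a null set,
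\[
|f(x)-f(y)|\le|x-y|^s(g_k(x)+g_k(y))\qquad\text{if }2^{-k-1}\le|x-y|<2^{-k}.
\]
The quasi-norm of $F^s_{p,q}$ is $\|f\|_{L_p}+\inf\|\{g_k\}\|_{L_p(\ell_q)}$, and that of $B^s_{p,q}$ is $\|f\|_{L_p}+\inf\|\{g_k\}\|_{\ell_q(L_p)}$; see \cite{GKZ,KYZ}. We write $a^s_{p,q}$ for the sequence space corresponding to $A^s_{p,q}$.

A median $m$ of $\phi$ with respect to a probability measure $\tau$ satisfies
\begin{equation}\label{med}
|m-c|^\sigma\le2\int|\phi-c|^\sigma d\tau,\qquad c\in\R,\ \sigma>0.
\end{equation}
Given $f$, let $m_Q$ be a median of $f$ on $Q$ with respect to Lebesgue measure, and put
\[
\delta_Q=\max_{R\in\cN(Q)}|m_R-m_Q|+|m_Q|\chi_{\cD_0}(Q).
\]
Fix smooth partitions of unity $\{\psi_Q\}_{Q\in\cD_k}$ with $\psi_Q\ge0$, $\operatorname{supp}\psi_Q\subset\frac32Q$ and $|\nabla\psi_Q|\lesssim2^k$. We say that $a\ge0$ \emph{controls} a sequence of locally Lipschitz functions $u_k$ if $u_0=0$ and
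\[
|u_{k+1}-u_k|\le a_k\ \text{ everywhere},\qquad|\nabla u_{k+1}|\le\sum_{j\le k}2^ja_j\ \text{ a.e.}
\]
The next lemma is a standard discretization; compare \cite{FJ,GKZ,SS}.

\begin{Lm}\label{disc}
\begin{enumerate}
\item We have $\|\delta\|_{a^s_{p,q}}\lesssim\|f\|_{A^s_{p,q}}$, and $\|\delta\|_{f^1_{p,\infty}}\lesssim\|f\|_{W^1_p}$ for $p>1$. The functions $f_0=0$, $f_{k+1}=\sum_{Q\in\cD_k}m_Q\psi_Q$ converge to $f$ a.e.\ and are controlled by $C\delta$.
\item If $s<1$ and $a\in a^s_{p,q}$ controls $\{u_k\}$, then $u=\lim u_k$ satisfies $\|u\|_{A^s_{p,q}}\lesssim\|a\|_{a^s_{p,q}}$.
\end{enumerate}
\end{Lm}
\begin{proof}
(1) Put $h_k=\sum_{j\ge k-4}2^{(k-j)s}g_j$. Then, outside a null set,
\begin{equation}\label{hk}
|f(x)-f(y)|\le2^{-ks}(h_k(x)+h_k(y))\qquad\text{if }|x-y|<2^{4-k}.
\end{equation}
In the Sobolev case \eqref{hk} holds with $h_k=CM|\nabla f|$ \cite{Ha}. Two applications of \eqref{med} give
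\[
2^{ks}\delta_k\lesssim(M[h_k^\sigma])^{1/\sigma}+\chi_{\{k=0\}}(M[|f|^\sigma])^{1/\sigma}.
\]
Take $\sigma<\min\{p,q\}$ and use the maximal inequalities. The assertions about $f_k$ follow from $\sum\psi_Q=1$ and the convergence of medians at Lebesgue points.

(2) We have $\sum_k\|a_k\|_{L_p}\lesssim\|a\|_{a^s_{p,q}}$, so $u_k\to u$ a.e.\ and in $L_p$. If $k\ge0$ and $|x-y|\le2^{-k}$, then
\begin{equation}\label{lip}
|u_k(x)-u_k(y)|\lesssim\sum_{j<k}2^{j-k}a^*_j(x).
\end{equation}
Also $|u-u_k|\le\sum_{j\ge k}a_j$. So a fractional gradient of $u$ is given by $g_k=C\sum_j2^{-\min\{s,1-s\}|j-k|}2^{js}a_j^*$ for $k\ge0$ and $g_k=2^{(k+1)s}|u|$ for $k<0$. It has the required quasi-norm.
\end{proof}

\subsection{Capacities}
From here to the end of Section~\ref{direct}, we fix $p\in[1,\infty)$, a scale $\rho$ and a diffuse measure $\fm$. Let $\cD^+=\{Q:c_Q>0\}=\{Q:\fm(Q)>0\}$. Clearly $c_Q\le w_Q$. For disjoint cubes $S$ and finite $\tau\ll\fm$, H\"older's inequality gives
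\begin{equation}\label{holder}
\sum_S\tau(S)\le\Bigl(\sum_Sc_S\Bigr)^{1/p}\|\{\cI_S(\tau)\}_S\|_{\ell_{p'}}.
\end{equation}
This has two immediate consequences.
\begin{itemize}
\item[(C1)] If disjoint cubes $S\subset Q$ cover $\fm$-almost all of $Q$, then $c_Q\le\sum c_S$.
\item[(C2)] Suppose that for each $k$ a Borel set is covered by disjoint cubes $S$ of level at least $k$, with $\sum c_S$ bounded independently of $k$. Then the set is $\fm$-null.
\end{itemize}
Let $Q\in\cD^+$ and $c_Q^+=\sum_{Q'}c_{Q'}$. For the children of $Q$, inequality \eqref{holder} is sharp: mix almost extremal measures with the weights $c_{Q'}/c_Q^+$. Thus $c_Q^{-1/p}=\|(w_Q^{-1/p},(c_Q^+)^{-1/p})\|_{\ell_{p'}}$, which is the classical series and parallel law. In other words,
\begin{equation}\label{rec}
c_Q=\min\{w_Q,c_Q^+\}\quad(p=1),\qquad
\frac{c_Q}{c_Q^+}=(1-\lambda_Q)^{p-1},\quad\lambda_Q:=\Bigl(\frac{c_Q}{w_Q}\Bigr)^{\frac1{p-1}}\quad(p>1).
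\end{equation}
Since $c_Q^+\le2^pw_Q$, we have $\kappa\le c_Q/c_Q^+\le1$, where $\kappa=\frac12$ for $p=1$ and $\kappa=(1+2^{p'})^{1-p}$ for $p>1$. On $\cD^+$ define
\[
H(Q)=\prod_{R\supsetneq Q}\frac{c_R}{c_R^+},\qquad\mu(Q)=c_QH(Q),\qquad\cB_j=\{Q\in\cD^+:\kappa^{j+1}<H(Q)\le\kappa^j\}.
\]
Put $\mu(Q)=0$ off $\cD^+$. Then $\mu(Q)=\sum\mu(Q')$. So $\mu$ is a measure on the space of \emph{chains} $Q_0\supset Q_1\supset\cdots$, $Q_k\in\cD_k$, if we identify a cube with the set of chains through it. The sum $\Sigma_Qa$ makes sense on chains too. A chain passes through the \emph{blocks} $\cB_0,\cB_1,\dots$ in order, without skipping any. For $p>1$, \eqref{rec} and $\lambda_Q\le1$ give
\begin{equation}\label{lam}
\sum_{Q\in\cB_j}\lambda_Q\lesssim1\qquad\text{along each chain.}
\end{equation}
We need a dyadic form of the Kellogg property.

\begin{Lm}\label{kellogg}
$H(D_k(x))\to0$ for $\fm$-a.e.\ $x$, and $H\to0$ along $\mu$-a.e.\ chain.
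\end{Lm}
\begin{proof}
Fix $t\in(0,1)$ and $P\in\cD_0$. The cubes $Q\subset P$ of a given level with $H(Q)\ge t$ satisfy $\sum c_Q\le\mu(P)/t$. So (C2) gives the first assertion.

It follows that the maximal cubes $S$ with $H(S)<t$ cover $\fm$-almost everything. They satisfy $H(S)\ge\kappa t$. If $H(R)\ge t$, then (C1) gives
\[
\mu(R)\le c_R\le\sum_{S\subset R}c_S\le(\kappa t)^{-1}\sum_{S\subset R}\mu(S).
\]
Thus the chains through the cubes $S$ have relative $\mu$-measure at least $\kappa t$ in every cube of $\cD^+$. By martingale convergence they have full measure.
\end{proof}

\subsection{The numbers $\theta_Q$}
Put $\theta_Q=0$ off $\cD^+$, and let $Q\in\cD^+$.

For $p=1$, put $\theta_Q=1$ if $c_Q^+\ge2^{s_0}w_Q$, or if the children of $Q$ in $\cD^+$ lie in a later block than $Q$. Otherwise put $\theta_Q=0$.

For $p>1$, let $C_0=(1-2^{-s_0})^{-1}$. Fix $K\ge\max\{2C_0,4(p-1)C_0\}$ with $(1-C_0/K)^{p-1}\ge2^{-s_0/2}$, and put
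\[
\bar\lambda_Q=\max_{R\supset Q}2^{-s_0(k(Q)-k(R))}\min\{1,K\lambda_R\}.
\]
Let $\theta_Q=\bar\lambda_Q$ if the maximum is attained at $R=Q$, and $\theta_Q=0$ otherwise. If $\theta_Q=0$, then $\bar\lambda_Q=2^{-s_0}\bar\lambda_{\widehat Q}$. If $\theta_Q<1$, then $K\lambda_Q\le\bar\lambda_Q<1$.

\begin{Lm}\label{theta}
The following properties hold.
\begin{itemize}
\item[(T1)] $w_Q\theta_Q^p\lesssim c_Q\theta_Q$, and $\sum_{Q\in\cB_j}\theta_Q\lesssim1$ along each chain.
\item[(T2)] $\prod_{Q\subsetneq S\subset R}(1-\theta_S)\lesssim(H(Q)/H(R))^2$ for $Q\subset R$ in $\cD^+$.
\item[(T3)] There is $c>0$ such that, if $\theta_T<1$, the cubes $S\subsetneq T$ with $\theta_S>0$ cover a set of measure at most $(1-c)|T|$.
\item[(T4)] For each $\gamma>1$ there is $N\ge1$ such that, if $\theta=1$ on $Q$ and on its descendants of the next $N$ levels, then $\mu(Q')\le\gamma2^{-n}\mu(Q)$ for all children $Q'$.
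\end{itemize}
\end{Lm}
\begin{proof}
In (T3) we may assume that $T\in\cD^+$.

\emph{Step 1: $p=1$.} If $\theta_Q=1$, then $c_Q<c_Q^+$, so $c_Q=w_Q$. This gives (T4) and the first part of (T1). Within a block a chain has one last cube, and at most $1+1/s_0$ cubes with $c_Q/c_Q^+\le2^{-s_0}$. This completes (T1). If $H(Q)\le H(R)/2$, the last cube of the block of $R$ on the way to $Q$ contributes a zero factor, which proves (T2).

If $\theta_T=0$, then $c_T^+<2^{s_0}w_T\le\sum w_{T'}$, so $c_{T'}<w_{T'}$ for some child $T'$. The maximal cubes $S\subset T'$ with $c_S=w_S$ are strictly smaller than $T'$ and have $H(S)=H(T')$. Therefore
\[
2^{s_0}w_{T'}\sum|S|/|T'|\le\sum w_S=\sum c_S\le c_{T'}<w_{T'}.
\]
They contain all subcubes of $T'$ with $\theta=1$, and (T3) follows.

\emph{Step 2: $p>1$.} Property (T1) follows from $\theta_Q\le K\lambda_Q$ and \eqref{lam}. In (T2) we may assume that all $\theta_S<1$. Then $\lambda_S\le\frac12$ and $K\sum\lambda_S\le\sum\bar\lambda_S\le C_0(1+\sum\theta_S)$. Hence
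\[
\prod(1-\theta_S)\le e^{1-4(p-1)\sum\lambda_S}\le e\prod(1-\lambda_S)^{2(p-1)}=e\,(H(Q)/H(R))^2.
\]

For (T3), let $S$ run over the maximal cubes in question, and put $l=k(S)-k(T)\ge1$. We have $K\sum_{S\subsetneq R\subset T}\lambda_R\le C_0$, so $H(S)\ge2^{-s_0/2}H(T)$. Consequently $\sum c_S\le2^{s_0/2}c_T$. On the other hand $K\lambda_S\ge\bar\lambda_S\ge2^{-s_0l}K\lambda_T$, whence
\[
c_S=w_S\lambda_S^{p-1}\ge2^{s_0lp}\frac{|S|}{|T|}w_T\,2^{-s_0l(p-1)}\lambda_T^{p-1}\ge2^{s_0}\frac{|S|}{|T|}c_T.
\]
Thus $\sum|S|\le2^{-s_0/2}|T|$.

For (T4), note that $y_R=1/\lambda_R\in[1,K]$ on all the cubes involved. By \eqref{rec}, for $R\in\cD_k$,
\[
y_R=1+(\rho_k/\rho_{k+1})^{p'}\Bigl(2^{-n}\sum_{R'}y_{R'}^{1-p}\Bigr)^{-1/(p-1)}.
\]
So the difference between the largest and the smallest value of $y$ on a generation shrinks by a factor of at least $2^{s_0p'}$ with each step up. For large $N$ the numbers $c_{Q'}$ are therefore almost equal, and $\mu(Q')/\mu(Q)=c_{Q'}/c_Q^+$.
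\end{proof}

Call $P$ \emph{interior} if $\theta=1$ on all of $\cN(P)$.

\begin{Lm}\label{carl}
The following families are Carleson:
\[
\cC_0=\cD_0\cup\{Q:0<\theta_Q<1\text{ or }\theta_Q\ne\theta_{\widehat Q}\},\qquad
\cC_1=\{P:\theta_P>0,\ P\text{ is not interior}\}.
\]
\end{Lm}
\begin{proof}
The \emph{successors} of $T\in\cC_0$ are the maximal cubes of $\cC_0$ strictly inside $T$. They have $\theta>0$ if $\theta_T=0$, and $\theta<1$ if $\theta_T=1$. So if $\theta_T<1$, every successor of the second generation lies in a cube $S\subsetneq T$ with $\theta_S>0$. By (T3), for every $T\in\cC_0$ the third generation covers at most $(1-c)|T|$. Hence $\cC_0$ is Carleson.

Let $\cC'$ consist of the cubes that lie in some $T\in\cC_0$ and touch $\partial T$. For a fixed $T$ their total volume is $O(|T|)$. If $Q\subset P\subset T$ and $Q$ touches $\partial T$, then $Q$ touches $\partial P$. So $\cC'\supset\cC_0$ is Carleson.

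Suppose that $Q_1\sim Q_2$ and $\theta_{Q_1}\ne\theta_{Q_2}$. Let $T_i$ be the smallest cube of $\cC_0$ containing $Q_i$, with $|T_1|\le|T_2|$, say. Since $\theta_{T_i}=\theta_{Q_i}$, we have $T_1\ne T_2$. Hence $Q_2\not\subset T_1$, and $Q_1\in\cC'$.

If $P\in\cC_1\setminus\cC_0$, then $\theta$ is not constant on $\cN(P)$. It therefore changes between two adjacent cubes near $P$, or between a cube near $P$ and its parent. So some cube of $\cC'$ has side comparable to $\ell(P)$ and lies within $C\ell(P)$ of $P$. It follows that $\cC_1$ is Carleson.
\end{proof}

\subsection{The measures $\tau_Q$}
The measure $\mu$ may be singular to $\fm$, so we modify it at very small scales. For $S\in\cD^+$ choose a probability measure $\nu_S\ll\fm$ on $S$ with $\cI_S(\nu_S)\le2c_S^{-1/p}$. Enumerate $\cD^+$. If $Q$ is the $i$th cube, put $\varepsilon_Q=2^{-i}w_Q^{-1/p}$ and choose $J$ with $\kappa^J\le\varepsilon_Q^p\mu(Q)$. Let $\mathcal F_Q$ be the family of maximal subcubes of $Q$ in $\cB_J$, and define
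\[
\tau_Q=\sum_{S\in\mathcal F_Q}\frac{\mu(S)}{\mu(Q)}\,\nu_S.
\]
This is a probability measure by Lemma~\ref{kellogg}. Note that $\varepsilon_Q\le c_Q^{-1/p}$ and $\|\varepsilon\|_\rho\le1$. For the standard scale, $\|\varepsilon\|_{f^s_{p,q}}\lesssim1$ for each $q$.

\section{Extension operator}\label{ext}
For each $Q$ choose a cube $Q^\circ\sim Q$ at which $\theta$ is largest, and put
\[
\eta_P=\theta_P\sum_{Q:\,Q^\circ=P}\psi_Q.
\]
Then $0\le\eta_P\le\theta_P\chi_{4P}$ and $|\nabla\eta_P|\lesssim2^{k(P)}\theta_P\chi_{4P}$. Also $\Lambda_k=\sum_{Q\in\cD_k}\theta_{Q^\circ}\psi_Q\le1$. If $R\in\cD_k$, $x\in\frac52R$ and $\psi_Q(x)>0$, then $Q\sim R$. Hence $\Lambda_k\ge\theta_R$ on $\frac52R$. In particular,
\begin{align}
&\Lambda_{k(R)}\ge\theta_R\ \text{ on }4P&&\text{if }P\subsetneq R,\label{damp}\\
&\Lambda_{k(P)+1}=1\ \text{ on }4P&&\text{if $P$ is interior}.\label{erase}
\end{align}

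Let now $\{\phi_Q\}$ be \emph{any} family of numbers, and define $\cO$ by \eqref{osc}. Put $u_0=0$ and
\begin{equation}\label{uk}
u_{k+1}=u_k+\sum_{P\in\cD_k}\eta_P(\phi_P-u_k),\qquad\text{so that}\qquad u_k(x)=\sum_R\pi_k(x,R)\phi_R.
\end{equation}
The extension is $u=\lim u_k$. It depends linearly on the numbers $\phi_Q$. By \eqref{uk},
\begin{equation}\label{step}
\theta_P|\phi_P-u_k|\le\cO_P\quad\text{on }4P,\qquad P\in\cD_k.
\end{equation}

\begin{Th}\label{inverse}
The sequence $C\cO^*$ controls $\{u_k\}$. Moreover, $\|u\|_{A^s_{p,q}}\lesssim\|\cO\|_{a^s_{p,q}}$ for $s<1$, and $\|u\|_{W^1_p}\lesssim\|\cO\|_{f^1_{p,\infty}}$ in the Sobolev case.
\end{Th}
\begin{proof}
By \eqref{step}, $|u_{k+1}-u_k|\le\cO_k^*$. Differentiating \eqref{uk} and iterating, we get
\[
\nabla u_{k+1}=\sum_{j\le k}\ \sum_{P\in\cD_j}(\phi_P-u_j)\nabla\eta_P\prod_{j<i\le k}(1-\Lambda_i).
\]
The term with index $P$ is $O(2^j\cO_P\chi_{4P})$. This proves the first assertion, and Lemma~\ref{disc} gives the second for $s<1$.

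By \eqref{erase}, an interior cube of level $j<k$ contributes nothing to the last sum. Hence
\[
|\nabla u_{k+1}|\lesssim\sup_j2^j\cO_j^*+\sum_j2^j(\cO\chi_{\cC_1})^*_j.
\]
By Lemma~\ref{carl} and \eqref{sparse} with $q=1$, the $L_p$-norm of the right-hand side is $O(\|\cO\|_{f^1_{p,\infty}})$. So is $\sum_k\|u_{k+1}-u_k\|_{L_p}$. Since $p>1$, weak compactness gives the Sobolev estimate.
\end{proof}

\section{Lebesgue points and extension operator}\label{leb}
Call a sequence $a$ \emph{moderate} if $\|a\|_\rho<\infty$, or if the scale is standard and $a\in f^s_{p,\infty}$.

\begin{Lm}\label{lebesgue}
If $a$ is moderate, then $\sum_ka_k<\infty$ $\fm$-a.e. If, in addition, $a$ controls $\{u_k\}$, then the trace of $u=\lim u_k$ is the $\fm$-a.e.\ pointwise limit of $u_k$.
\end{Lm}
\begin{proof}
For every finite measure $\tau$, H\"older's inequality gives
\begin{equation}\label{tail}
\int\sum_{j\ge k}a_j\,d\tau\le\cI_{\ge k}(\tau)\|a\|_\rho.
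\end{equation}
Since $\fm$ is diffuse, this proves the first assertion when $\|a\|_\rho<\infty$. In the other case apply it to $a^\sharp$ from Lemma~\ref{major}.

The sequence $\tilde a_Q=\fint_Q\Sigma_Qa\,dx$ is moderate as well. Indeed, $\|\tilde a_k\|_{L_p}\le\sum_{j\ge k}\|a_j\|_{L_p}$ gives $\|\tilde a\|_\rho\lesssim\|a\|_\rho$, and in the other case $\tilde a\lesssim\bar a+\widetilde{a^\sharp}$. For $2^{-k-1}<r\le2^{-k}$, estimate \eqref{lip} gives
\[
\fint_{Q_r(x)}|u(y)-u_k(x)|\,dy\lesssim\tilde a^*_k(x)+\sum_{j<k}2^{j-k}a_j^*(x).
\]
By the first assertion, the right-hand side tends to $0$ for $\fm$-a.e.\ $x$.
\end{proof}

Apply this to the functions $f_k$ of Lemma~\ref{disc}. If $\delta$ is moderate, then $f$ has a trace, $\Tr f(x)=\lim m_{D_k(x)}$ $\fm$-a.e., and
\begin{equation}\label{trace}
|\Tr f-m_Q|\le\Sigma_Q\delta\qquad\text{$\fm$-a.e.\ on }Q.
\end{equation}

\begin{Th}\label{right}
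Suppose that $\cO$ is moderate and $\phi_{D_k(x)}\to\phi(x)$ $\fm$-a.e. Then the functions \eqref{uk} converge to $\phi$ $\fm$-a.e., and $\Tr u=\phi$.
\end{Th}
\begin{proof}
By (T2) and Lemma~\ref{kellogg}, for $\fm$-a.e.\ $x$ we have $\prod_{k\ge l}(1-\theta_k(x))=0$ for all $l$. Hence $\sum_k\theta_k(x)=\infty$. By \eqref{step} and Lemma~\ref{lebesgue},
\[
\sum_k\theta_k(x)|\phi_{D_k(x)}-u_k(x)|\le\sum_k\cO_k(x)<\infty\qquad\text{$\fm$-a.e.}
\]
Both $\phi_{D_k(x)}$ and $u_k(x)$ converge $\fm$-a.e., so their limits agree. Apply Lemma~\ref{lebesgue} once more.
\end{proof}

\section{The direct trace theorem}\label{direct}
\subsection{Hardy inequalities}
For $b\ge0$, $Q\in\cD^+$ and $\sigma\in(0,1]$, put
\[
(X_\sigma b)_Q=\Bigl(\fint_Q(\Sigma_Qb)^\sigma d\mu\Bigr)^{1/\sigma},\qquad
(Vb)_Q=\sum_{R\supset Q}b_R\prod_{Q\subsetneq S\subset R}(1-\theta_S).
\]
Let $\|b\|_{\rho,Q}$ be the norm of the part of $b$ indexed by the subcubes of $Q$.

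\begin{Lm}\label{hardy}
We have $\|\theta X_1b\|_\rho+\|\theta Vb\|_\rho\lesssim\|b\|_\rho$ and $(X_1b)_Q\lesssim c_Q^{-1/p}\|b\|_{\rho,Q}$.
\end{Lm}
\begin{proof}
Let $\Sigma^ib$ be the sum of $b_R$ over the cubes $R\in\cB_i$ of a chain, and put $\beta_i=\|b\chi_{\cB_i}\|_\rho$. We claim that
\begin{equation}\label{block}
\|\Sigma^ib\|_{L_p(\mu)}\lesssim\kappa^{i/p}\beta_i.
\end{equation}
For $p=1$ this follows from $\mu(R)\le H(R)w_R$. For $p>1$, H\"older's inequality and \eqref{lam} give $(\Sigma^ib)^p\lesssim\sum\lambda_R^{1-p}b_R^p$ along the chain, while $\mu(R)\lambda_R^{1-p}=H(R)w_R$.

Suppose that $y\ge0$ satisfies $y_Q^p\le\fint_QY^pd\mu$ for all $Q\in\cB_j$ and some function $Y\ge0$ on chains. By (T1),
\[
\|\theta y\chi_{\cB_j}\|_\rho^p\lesssim\kappa^{-j}\sum_{Q\in\cB_j}\theta_Q\int_QY^pd\mu\lesssim\kappa^{-j}\|Y\|^p_{L_p(\mu)}.
\]
For $y=X_1b$ we can take $Y=\sum_{i\ge j}\Sigma^ib$. For $y=Vb$, (T2) allows $Y=C\sum_{i\le j}\kappa^{2(j-i)}\Sigma^ib$. Thus
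\[
\|\theta X_1b\,\chi_{\cB_j}\|_\rho\lesssim\sum_{i\ge j}\kappa^{(i-j)/p}\beta_i,\qquad
\|\theta Vb\,\chi_{\cB_j}\|_\rho\lesssim\sum_{i\le j}\kappa^{(j-i)(2-1/p)}\beta_i.
\]
Taking $\ell_p$-norms in $j$ proves the first assertion. For $Q\in\cB_j$, apply \eqref{block} to the part of $b$ inside $Q$. This gives $(X_1b)_Q\lesssim(\kappa^j/\mu(Q))^{1/p}\|b\|_{\rho,Q}$, which is the second assertion.
\end{proof}

\begin{Lm}\label{hardyF}
Let the scale be standard, $q\in(0,\infty]$, $\sigma\in(0,1]$ and $\sigma<\min\{p,q\}$. Then
\[
\|\theta Vb\|_{f^s_{p,q}}+\|\theta X_\sigma b\|_{f^s_{p,q}}\lesssim\|b\|_{f^s_{p,q}},\qquad
\|\theta X_1b\|_{f^s_{p,\infty}}\lesssim\|b\|_{f^s_{p,\infty}}.
\]
\end{Lm}
\begin{proof}
Apply Lemma~\ref{major} to $b$ and $\cC_0$. Since $X_1b\lesssim\bar b+X_1b^\sharp$ and $f^s_{p,p}\subset f^s_{p,\infty}$, the last estimate follows from Lemma~\ref{hardy}.

\emph{Step 1: the operator $V$.} If $\theta_Q>0$ and $Q\notin\cC_0$, then $\theta_{\widehat Q}=1$ and $(Vb)_Q=b_Q$. Let $Q\in\cC_0$. Then $b_Q\le b_Q^\sharp$, and a cube $R\supsetneq Q$ contributes to $(Vb)_Q$ only if $\theta_R<1$. Let $S$ be the smallest cube of $\mathcal P$ containing such an $R$. If $S\ne R$, the definition of $\cC_0$ shows that $\theta=0$ on all cubes from $R$ to $S$. So the products attached to $R$ and to $S$ are equal. The last assertion of Lemma~\ref{major} now gives $(Vb)_Q\lesssim(Vb^\sharp)_Q$. By \eqref{sparse} and Lemma~\ref{hardy},
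\[
\|\theta Vb\,\chi_{\cC_0}\|_{f^s_{p,q}}\lesssim\|\theta Vb^\sharp\|_\rho\lesssim\|b\|_{f^s_{p,\infty}}.
\]

\emph{Step 2: the operator $X_\sigma$.} Take $N$ from (T4) with $\gamma=2^{s\sigma/2}$. Let $\cC$ consist of the cubes that contain a cube of $\cC_0$ at most $N$ levels below them. This family is Carleson. Since $X_\sigma b\le X_1b$, the sequence $y=b+\theta X_\sigma b\,\chi_\cC$ satisfies $\|y\|_{f^s_{p,q}}\lesssim\|b\|_{f^s_{p,q}}$ by \eqref{sparse}.

It remains to consider $Q\in\cD_k\setminus\cC$ with $\theta_Q>0$. Follow a chain from $Q$ to its first cube $S\in\cC$, if there is one. Property (T4) applies to every cube before $S$, and $\theta_S=1$. By the subadditivity of $t\mapsto t^\sigma$,
\[
(X_\sigma b)_Q^\sigma\le\sum_{R\subset Q}\gamma^{k(R)-k}\frac{|R|}{|Q|}\,y_R^\sigma.
\]
Thus on $Q$ we have
\[
(2^{ks}(X_\sigma b)_Q)^\sigma\lesssim\sum_{l\ge0}2^{-s\sigma l/2}M[(2^{(k+l)s}y_{k+l})^\sigma].
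\]
Apply the Fefferman--Stein inequality in $L_{p/\sigma}(\ell_{q/\sigma})$.
\end{proof}

\subsection{Oscillations of a trace}
Let $f$ be a function whose sequence $\delta$ is moderate. Given numbers $\phi_Q$, put $z_Q=|\phi_Q-m_Q|$ on $\cD^+$ and $z_Q=0$ elsewhere.

\begin{Lm}\label{point}
For arbitrary numbers $\phi_Q$ we have $\cO\le\theta z+\theta V(\delta+(\theta z)^*)$.
\end{Lm}
\begin{proof}
Let $P\in\cD_k\cap\cD^+$ have the ancestors $P_0\supset\dots\supset P_k=P$, and let $x\in4P$. Put
\[
E_i=\sum_R\pi_i(x,R)|m_{P_i}-\phi_R|.
\]
Then $E_0=|m_{P_0}|\le\delta_{P_0}$. If $i<k$, $R\in\cD_i$ and $\eta_R(x)>0$, then $R\in\cN(P_{i+1})$. By \eqref{pi} and \eqref{damp},
\begin{align*}
E_{i+1}&\le(1-\Lambda_i(x))(E_i+\delta_{P_{i+1}})+\sum_{R\in\cD_i}\eta_R(x)(\delta_{P_{i+1}}+z_R)\\
&\le(1-\theta_{P_i})E_i+\delta_{P_{i+1}}+(\theta z)^*_{P_{i+1}}.
\end{align*}
Hence $E_k\le(V(\delta+(\theta z)^*))_P$. The sum in \eqref{osc} is at most $z_P+E_k$.
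\end{proof}

\begin{Th}\label{dirth}
Let $\phi=\Tr f$. Let the numbers $\phi_Q$ be either the medians or the means of $\phi$ with respect to $\tau_Q$. Then $\phi_{D_k(x)}\to\phi(x)$ $\fm$-a.e., and
\[
\|\theta z\|_\rho+\|\cO\|_\rho\lesssim\|\delta\|_\rho.
\]
For the standard scale we also have
\[
\|\theta z\|_{f^s_{p,q}}+\|\cO\|_{f^s_{p,q}}\lesssim\|\delta\|_{f^s_{p,q}},
\]
with any $q\in(0,\infty]$ for medians, and with $q=\infty$ for means.
\end{Th}
\begin{proof}
\emph{Step 1.} Let $b\ge0$ and $Q\in\cD^+$. The part of $\Sigma_Qb$ that comes from the cubes above $\mathcal F_Q$ has the same distribution under $\tau_Q$ as under $\mu/\mu(Q)$. Therefore
\begin{equation}\label{split}
\Bigl(\int(\Sigma_Qb)^\sigma d\tau_Q\Bigr)^{1/\sigma}\lesssim(X_\sigma b)_Q+r_Q(b),\qquad
r_Q(b):=\sum_{S\in\mathcal F_Q}\frac{\mu(S)}{\mu(Q)}\int\Sigma_Sb\,d\nu_S.
\end{equation}
We have $\int\Sigma_Sb\,d\nu_S\le2c_S^{-1/p}\|b\|_{\rho,S}$ and $\mu(S)/c_S\le\kappa^J$. So Jensen's inequality gives
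\begin{equation}\label{rQ}
r_Q(b)\le2(\kappa^J/\mu(Q))^{1/p}\|b\|_{\rho,Q}\le2\varepsilon_Q\|b\|_{\rho,Q}.
\end{equation}
For the standard scale, apply this to $b=\bar\delta\chi_{\mathcal F_Q}+\delta^\sharp$. The cubes of $\mathcal F_Q$ are disjoint, so Lemma~\ref{major} gives $r_Q(\delta)\lesssim\varepsilon_Q\|\delta\|_{f^s_{p,\infty}}$.

By \eqref{trace} and \eqref{med}, $z_Q$ is bounded by a multiple of the left-hand side of \eqref{split} with $b=\delta$. Here $\sigma\in(0,1]$ is arbitrary for medians, and $\sigma=1$ for means; in particular the means exist. The estimates for $\theta z$ now follow from Lemmas~\ref{hardy} and~\ref{hardyF}. The same lemmas and Lemma~\ref{point} give the estimates for $\cO$.

\emph{Step 2.} By \eqref{split}, \eqref{rQ} and Lemma~\ref{hardy}, $\int\Sigma_Qb\,d\tau_Q\lesssim c_Q^{-1/p}\|b\|_{\rho,Q}$. Take $b=\delta$ if $\|\delta\|_\rho<\infty$, and $b=\delta^\sharp$ otherwise. Then $z_Q\lesssim c_Q^{-1/p}\|b\|_{\rho,Q}$, with the extra term $\bar\delta_Q$ in the second case. We have $\bar\delta_k\to0$ $\fm$-a.e.\ by Lemma~\ref{lebesgue}.

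For $t>0$, the maximal cubes of level at least $k$ with $\|b\|^p_{\rho,Q}>tc_Q$ satisfy $\sum c_Q\le\|b\|_\rho^p/t$. By (C2), $\fm$-a.e.\ point lies in only finitely many cubes with $\|b\|^p_{\rho,Q}>tc_Q$. Thus $z_k\to0$ $\fm$-a.e. Since $m_{D_k(x)}\to\phi(x)$ $\fm$-a.e., the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{F}]
We use the standard scale. If $\phi=\Tr f$, then Theorem~\ref{dirth} and Lemma~\ref{disc} give \eqref{L} and $\|\cO(\phi)\|_{f^s_{p,q}}\lesssim\|f\|_{F^s_{p,q}}$. The converse follows from Theorems~\ref{inverse} and~\ref{right}. The Sobolev case is the same.

To define the linear operator, use the means $\phi_Q=\int\phi\,d\tau_Q$ in \eqref{uk} and put $\operatorname{Ext}\phi=u$. This depends only on the $\fm$-class of $\phi$, and linearly. By Theorems~\ref{dirth}, \ref{inverse} and~\ref{right}, $\Tr u=\phi$. The same theorems show that $\operatorname{Ext}$ is bounded for $q=\infty$ and in the Sobolev case.

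Let $q<\infty$ and $\phi=\Tr f$ with $f\in F^s_{p,q}$. Put $\phi'_Q=m_Q$ if $Q$ is interior, and $\phi'_Q=\phi_Q$ otherwise. Let primes mark the objects built from these numbers. Then $\theta z'=\theta z\chi_{\cC_1}$. By \eqref{sparse} and Theorem~\ref{dirth}, $\|\theta z'\|_{f^s_{p,q}}\lesssim\|\delta\|_{f^s_{p,\infty}}$. Lemmas~\ref{point} and~\ref{hardyF} and Theorem~\ref{inverse} therefore give
\[
\|u'\|_{F^s_{p,q}}\lesssim\|\cO'\|_{f^s_{p,q}}\lesssim\|f\|_{F^s_{p,q}}.
\]
By \eqref{erase}, $\pi_{k+1}(x,P)=0$ for each interior $P$ of level less than $k$. Hence $|u_{k+1}-u'_{k+1}|\le(\theta z)^*_k$, which tends to $0$ in $L_p$. So $u=u'$ a.e., and $\operatorname{Ext}$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $s_0=s-\epsilon$. The measure $\fm$ is diffuse for each $\rho\in\mathcal W$. Every sequence in $b^s_{p,q}$ is moderate for the scale $2^{ks_0}$, so Lemma~\ref{lebesgue} applies to it.

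\emph{Step 1: $q<p$.} By H\"older's inequality, $\|a\|_{b^s_{p,q}}\le\|a\|_\rho$ for $\rho\in\mathcal W$. So Theorems~\ref{inverse} and~\ref{right} give $\|\phi\|_{B^s_{p,q}|^\fm}\lesssim\|\phi\|_{\mathfrak B_\rho}$. Conversely, let $\phi=\Tr f$ with $f\ne0$, and put
\[
t_k=\sup_j2^{-\epsilon|k-j|}2^{js}\|\delta_j\|_{L_p},\qquad\omega_k=(t_k/\|t\|_{\ell_q})^{-q/r}.
\]
Since $q/r=1-q/p\in(0,1)$, the corresponding scale belongs to $\mathcal W$. Also
\[
\|\delta\|_\rho\le\|\omega t\|_{\ell_p}=\|t\|_{\ell_q}\lesssim\|f\|_{B^s_{p,q}}.
\]
Now apply Theorem~\ref{dirth}.

\emph{Step 2: $q>p$.} Here $\|\delta\|_\rho\le\|\delta\|_{b^s_{p,q}}$ for all $\rho\in\mathcal W$, so Theorem~\ref{dirth} gives one inequality. For the other, let $S=\sup_{\mathcal W}\|\phi\|_{\mathfrak B_\rho}<\infty$. We use a minimax argument.

Let $\mathcal K$ be the convex set of all $a\in b^{s_0}_{p,p}$ that control a sequence converging to $\phi$ $\fm$-a.e. The sets $\{a\in\mathcal K:\|a\|_{b^{s_0}_{p,p}}\le C\}$ are compact for termwise convergence. Indeed, let $a^{(i)}$ lie in such a set and control $\{u_k^{(i)}\}$. By the Arzel\`a--Ascoli theorem we may assume that $a^{(i)}\to a$ termwise and $u_k^{(i)}\to u_k$ locally uniformly. Then $a$ controls $\{u_k\}$. By \eqref{tail} for the scale $2^{ks_0}$ and Fatou's lemma, $\int|\phi-u_k|\,d\tau\le C\cI_{\ge k}(\tau)$ for finite $\tau\ll\fm$. The sequence $u_k$ converges $\fm$-a.e.\ and $\fm$ is diffuse, so its limit is $\phi$.

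Let $\Gamma$ consist of the sequences $\gamma=\{\omega_k^p\}$ that come from $\mathcal W$ and satisfy $\omega_{k+1}=2^{-\epsilon}\omega_k$ for all large $k$. This set is convex, because $r/p=(q/p)'\ge1$. On $\mathcal K\times\Gamma$ the function
\[
\Phi(a,\gamma)=\sum_k\gamma_k2^{ksp}\|a_k\|_{L_p}^p
\]
is finite, convex in $a$ and affine in $\gamma$. Its sublevel sets in $a$ are compact. By Theorems~\ref{inverse} and~\ref{right}, $\inf_a\Phi(a,\gamma)\le C_1S^p$ for each $\gamma\in\Gamma$.

Let $L>C_1S^p$ and $\gamma^1,\dots,\gamma^m\in\Gamma$. Then some $a\in\mathcal K$ satisfies $\Phi(a,\gamma^i)\le L$ for all $i$. Otherwise separation in $\R^m$ would give a convex combination $\gamma$ of the $\gamma^i$ with $\inf_a\Phi(a,\gamma)\ge L$. By compactness, one $a$ satisfies $\Phi(a,\gamma)\le L$ for all $\gamma\in\Gamma$.

Each nonzero finitely supported $\gamma\ge0$ in the unit ball of $\ell_{r/p}$ is dominated by $\{\sum_j2^{-\epsilon p|k-j|}\gamma_j\}_k\in C\Gamma$. By duality, $\|a\|^p_{b^s_{p,q}}\lesssim L$. Lemmas~\ref{disc} and~\ref{lebesgue} now give an extension of $\phi$ with quasi-norm $O(L^{1/p})$. Let $L\downarrow C_1S^p$.
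\end{proof}

\begin{proof}[Proofs of Corollary~\ref{qe} and Theorem~\ref{dich}]
The corollary follows from Theorem~\ref{F} and Lemma~\ref{examples}(2) below.

If $s>n/p$, the traces are the restrictions of continuous functions to the $0$-thick set $\operatorname{supp}\fm$. A bounded linear extension operator is then given by \cite[Theorems~1.2 and~1.3]{Ch} with $d=0$ in the Besov case, and by Theorem~\ref{F} in the Lizorkin--Triebel case. If $s\le n/p$ and either $A=F$ or $q=p$, use Theorem~\ref{F} and Lemma~\ref{examples}(1). The remaining cases are covered by Theorem~\ref{counter} below.
\end{proof}

\section{Examples}\label{exam}
\subsection{Diffuse measures}

\begin{Lm}\label{examples}
Let $s\in(0,1]$. The following measures are $(s,p)$-diffuse:
\begin{enumerate}
\item every locally finite $\fm\ll\mathcal H^d$ with $s>\frac{n-d}p$;
\item for $p>1$ and a Borel set $E$, the measure defined by $\fm(G)=\infty$ if $C_{s,p}(G\cap E)>0$, and $\fm(G)=0$ otherwise.
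\end{enumerate}
\end{Lm}
\begin{proof}
(1) Inside $P\in\cD_0$, the maximal cubes with $\fm(R)>t\ell(R)^d$ satisfy $\sum\ell(R)^d\le\fm(P)/t$. Thus $\sup_k2^{kd}\fm(D_k(x))<\infty$ for $\mathcal H^d$-a.e.\ $x$, hence for $\fm$-a.e.\ $x$. So every set of positive measure carries a normalized restriction $\tau$ of $\fm$ with $\tau(R)\le C\ell(R)^d$ for all $R\in\cD$. The contribution of level $k$ to $\cI_{\ge0}(\tau)$ is at most
\[
\max_{R\in\cD_k}(\tau(R)/w_R)^{1/p}\le C^{1/p}2^{-k(s-(n-d)/p)}.
\]

(2) Let $G_s$ be the Bessel kernel. A Borel set of positive capacity carries a probability measure $\tau$ with $G_s*\tau\in L_{p'}$, and such a measure vanishes on sets of capacity zero \cite[Chapter~2]{AH}. We have $\sum_k2^{k(n-s)}\tau(D_k(\cdot))\lesssim G_s*\tau$. Therefore
\[
\cI_{\ge0}(\tau)^{p'}=\int\sum_k\bigl(2^{k(n-s)}\tau(D_k(x))\bigr)^{p'}dx<\infty.
\]
Since $p'<\infty$, it follows that $\cI_{\ge k}(\tau)\to0$.
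\end{proof}

\subsection{A set without linear extension operators}
A \emph{piece} is a pair $e=(\alpha,Z)$, where $\alpha\ge0$ is an integer and $Z\subset\mathbb N$ is a finite set containing $1,\dots,\alpha+2$. Let $E_e$ be the set of points of $[0,1)^n$ whose coordinates have the binary digit $0$ in all positions from $Z$. Put $E_e'=E_e+(2^{-\alpha-1},0,\dots,0)$. Both sets are finite unions of dyadic cubes in $[0,2^{-\alpha})^n$, and they are at distance at least $2^{-\alpha-2}$ from each other.

Translate the countably many pairs $(E_e,E'_e)$ by distinct vectors of $10\mathbb Z^n$, keeping the notation. Let $E$ be the union of the closures of all these sets, and let $\fm=\mathcal L^n\lfloor_E$.

\begin{Th}\label{counter}
Let $s\in(0,1)$, $1\le p\le n/s$, $q\in(0,\infty]$ and $q\ne p$. Then $B^s_{p,q}|^\fm$ has no bounded linear extension operator.
\end{Th}
\begin{proof}
Suppose that $T$ is such an operator. Constants may now depend on its norm.

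\emph{Step 1: reduction to arrays.} Put $z_{e,j}=\#(Z\cap[1,j])$. Each of $E_e$ and $E_e'$ meets $2^{n(j-z_{e,j})}$ cubes of $\cD_j$, in sets of equal measure. For a finite set $F$ of pieces and an array $a=\{a_{e,j}\}$ put
\[
v_{e,j}=2^{js-nz_{e,j}/p},\qquad[a]_F=\Bigl\|\Bigl\{\Bigl(\sum_{e\in F}|v_{e,j}a_{e,j}|^p\Bigr)^{1/p}\Bigr\}_{j\ge1}\Bigr\|_{\ell_q}.
\]
Call a finitely supported array \emph{admissible} if, for each $e\in F$, we have $\sum_ja_{e,j}=1$ and $a_{e,j}=0$ for $j<\alpha+2$. For any signs $\epsilon_e$, the function
\[
\sum_{e\in F}\sum_j\epsilon_ea_{e,j}\bigl(1-2^j\dist(\cdot,E_e)\bigr)_+
\]
then has the trace $\phi_\epsilon=\sum_{e\in F}\epsilon_e\chi_{E_e}$. By Lemma~\ref{disc}(2), $\|\phi_\epsilon\|_{B^s_{p,q}|^\fm}\lesssim[a]_F$.

Let $\Delta_jf$ be the difference of the Lebesgue averages of $f$ over $D_j(\cdot)$ and $D_{j-1}(\cdot)$, and put
\[
\xi_{e,j}(f)=\fint_{E_e}\Delta_jf\,dx-\fint_{E'_e}\Delta_jf\,dx.
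\]
This vanishes unless $j\in Z$ and $j>\alpha$. Also $\sum_j\xi_{e,j}(f)=\fint_{E_e}f-\fint_{E_e'}f$. By Jensen's inequality and \eqref{hk},
\[
[\xi(f)]_F\lesssim\|\{2^{js}\|\Delta_jf\|_{L_p}\}\|_{\ell_q}\lesssim\|f\|_{B^s_{p,q}}.
\]
Put $\zeta_{e,j}=\xi_{e,j}(T\chi_{E_e})$, so that $\sum_j\zeta_{e,j}=1$.

We extract the diagonal by the usual averaging over independent random signs. Let $Y_j=\{v_{e,j}\xi_{e,j}(T\phi_\epsilon)\}_{e\in F}\in\ell_p$. Since $\zeta_{e,j}=\mathbb E[\epsilon_e\xi_{e,j}(T\phi_\epsilon)]$, we have $\|\{v_{e,j}\zeta_{e,j}\}_{e\in F}\|_{\ell_p}\le\mathbb E\|Y_j\|$. Moreover $\mathbb E\|Y_j\|\lesssim(\mathbb E\|Y_j\|^q)^{1/q}$, by Jensen's inequality if $q\ge1$ and by Kahane's inequality \cite[Chapter~4]{LT} if $q<1$. Taking $\ell_q$-quasi-norms in $j$, we obtain
\begin{equation}\label{diag}
[\zeta]_F\lesssim[a]_F\qquad\text{for every finite $F$ and every admissible $a$.}
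\end{equation}
Below, $L$ is a large integer and intervals consist of integers.

\emph{Step 2: $sp=n$ and $q\le1$.} Here $q<p$. To each dyadic subinterval $I=(\alpha,\beta]$ of $I_0=(0,2^{L+1}]$ of length at least $2$, attach the piece $(\alpha,[1,\beta])$. Then $v_{I,j}=1$ on $I$ and $\sum_{j\in I}\zeta_{I,j}=1$. For $i<L$, choose a half $I_{i+1}$ of $I_i$ such that
\[
\sum_{j\in I_i\setminus I_{i+1}}|\zeta_{I_i,j}|\ge\tfrac12.
\]
Let $F=\{I_0,\dots,I_{L-1}\}$. The sets $I_i\setminus I_{i+1}$ are disjoint, so $[\zeta]_F\ge\frac12L^{1/q}$. The admissible array concentrated at the right endpoint of $I_L$ has $[a]_F=L^{1/p}$. This contradicts \eqref{diag} for large $L$.

\emph{Step 3: pieces for the other cases.} Put $t=2^{-nL/p}$, and let $q'=\infty$ if $q\le1$. We construct disjoint intervals $J_1,\dots,J_L\subset[3,\infty)$ and positive numbers $U_j$. For each edge $e=\{k,l\}$, $k<l$, of the complete graph on $\{1,\dots,L\}$ we construct a piece $(0,Z_e)$ with $Z_e\subset\{1,2\}\cup J_k\cup J_l$. They will have the following properties, uniformly in $L$.
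\begin{itemize}
\item[(a)] $v_{e,j}\approx U_j$ for $j\in Z_e\setminus\{1,2\}$, and $\|\{1/U_j\}_{j\in J_k}\|_{\ell_{q'}}\lesssim1/t$.
\item[(b)] For each $k$ there is a probability vector $\{y_j\}$, supported in $J_k\cap\bigcap_{e\ni k}Z_e$, with $\|\{y_jU_j\}\|_{\ell_q}\lesssim t$.
\end{itemize}

Let $sp<n$. Put $h_0=2$, and $h_k=N^k$, $i_k=\lceil h_ksp/n\rceil+L$ for $k\ge1$. Take $N$ so large that $i_k$ is strictly increasing and $i_k\le h_k-h_{k-1}$. Put $J_k=(h_{k-1},h_k]$. Let $Z_e$ consist of $1$, $2$, the last $i_k-2$ elements of $J_k$, and the last $i_l-i_k$ elements of $J_l$. Then (a) and (b) hold with $U_j=t\,2^{(n/p-s)(h_k-j)}$ on $J_k$, and with $y$ the unit mass at $h_k$.

Let $sp=n$ and $q>1$. Put $h_{k+1}=\lceil(2^{sh_k}/t)^{q'}\rceil$, where $h_1\ge2$ is so large that always $h_{k+1}\ge4h_k$. Put $J_k=(h_k,h_{k+1}]$ and
\[
Z_e=\{1,2\}\cup(h_k+2,\,h_{k+1}]\cup(h_{k+1}+h_l-h_k,\,h_{l+1}].
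\]
On the last two intervals, $j-z_{e,j}$ equals $h_k$ and $h_l$ respectively. So (a) and (b) hold with $U_j=2^{sh_k}$ on $J_k$, and with $y$ uniform on $(2h_k,h_{k+1}]$.

\emph{Step 4: a tournament.} We have $v_{e,1}\approx v_{e,2}\approx1$. By (b) and \eqref{diag} with $F=\{e\}$, $|\zeta_{e,1}|+|\zeta_{e,2}|\lesssim t$. For large $L$, each edge $e$ therefore has an endpoint $k$ with $|\sum_{j\in J_k}\zeta_{e,j}|\ge\frac14$. Choose one and call it the \emph{head} of $e$. The other endpoint is the \emph{tail}.

Let $F$ be a set of edges, of which $n_k$ have head $k$ and $n_k'$ have tail $k$. By (a) and the inequalities of Minkowski and H\"older, $[\zeta]_F\gtrsim t\|\{n_k^{1/p}\}\|_{\ell_q}$. Using (b) at the tails, we get an admissible array with $[a]_F\lesssim t\|\{(n_k')^{1/p}\}\|_{\ell_q}$. Hence \eqref{diag} gives
\[
\|\{n_k^{1/p}\}_k\|_{\ell_q}\lesssim\|\{(n'_k)^{1/p}\}_k\|_{\ell_q}.
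\]
Some vertex is the tail of $m\ge(L-1)/2$ edges. For these edges the inequality reads $m^{1/q}\lesssim m^{1/p}$. Some vertex is the head of $m\ge(L-1)/2$ edges, and for those it reads $m^{1/p}\lesssim m^{1/q}$. Letting $L\to\infty$, we get $q=p$, a contradiction.
\end{proof}

\end{document}
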